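\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\CP}{\mathbb P}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\Trd}{\operatorname{Trd}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SB}{\operatorname{SB}}
\newcommand{\PGL}{\operatorname{PGL}}

\begin{document}
\title{Rationality of norm varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the standard norm variety of a mod $\ell$ symbol is geometrically rational, for all primes $\ell$ and symbols of any length $n\geq 2$. This strengthens Schreieder's theorem that it is geometrically retract rational. For $\ell=3$ and $n\leq 5$, over any field of characteristic zero containing the cube roots of unity, we show that it is rational if and only if the symbol vanishes. In particular, mod $3$ symbols of length four and five have generic splitting varieties. For all $\ell$ and $n$, we show that a rational point implies unirationality.
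\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $\ell$, a field $k$ of characteristic zero and a tuple $\alpha=(a_1,\dots,a_n)\in(k^*)^n$ with $n\geq 2$. We write $\{\alpha\}\in K^M_n(k)/\ell$ for its symbol. The standard norm variety $X_{\alpha,\ell}$ is a smooth projective variety of dimension $\ell^{n-1}-1$ whose function field splits $\{\alpha\}$. It is the main geometric input in the proof of the Bloch--Kato conjecture, see \cite{Ros,SJ,Voe}.

Over $\bar k$, this variety is rationally connected by Asok \cite{Aso}, $\A^1$-connected by Balwe--Hogadi--Sawant \cite{BHS}, and retract rational by Schreieder \cite{Sch}. It is known to be rational over $\bar k$ if $\ell=2$ or $n\leq 3$, by Nguyen's explicit models \cite{Ngu}. For $\ell\geq5$, its construction involves tori that are not stably rational. For this reason it was proposed in \cite[Remark 3.1]{Sch} as a candidate for a retract rational variety over $\bar k$ that is not stably rational. Such varieties do exist: Gong, Liang and Xu \cite{GLX} recently built one from a closely related torus. Our first result shows that norm varieties are never of this kind.

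\begin{theorem}\label{thm:geom}
For all $\ell$ and $\alpha$, the variety $X_{\alpha,\ell}$ is geometrically rational. More precisely, it is rational over $k(\sqrt[\ell]{a_1})$. If $\mu_\ell\subset k$, it is rational over every extension of $k$ that splits $\{a_1,a_2\}$.
\end{theorem}

Like the argument in \cite{Sch}, the proof also applies to the analogous construction in positive characteristic.

This leaves the question of rationality over $k$. Assume, as is usual in this subject, that $\mu_\ell\subset k$. A rational point of $X_{\alpha,\ell}$ forces $\{\alpha\}=0$, so the best possible statement would be:
\begin{equation}\label{eq:best}
X_{\alpha,\ell}\text{ is rational over }k\quad\Longleftrightarrow\quad\{\alpha\}=0 .
\end{equation}
This holds for $n=2$ and for $\ell=2$, where $X_{\alpha,\ell}$ is birational to a Severi--Brauer variety and to the quadric of a Pfister neighbour, respectively \cite{Ngu}. If it holds over all extensions of $k$, then $X_{\alpha,\ell}$ is a \emph{generic splitting variety}: it has a point over exactly those fields that split $\{\alpha\}$. To our knowledge, such varieties have so far been available only for $\ell=2$ or $n\leq 3$, cf.\ \cite{Aso} and \cite[\S2]{Ngu}. Most of this paper is devoted to the following cases of \eqref{eq:best}.

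\begin{theorem}\label{thm:three}
Assume that $\mu_3\subset k$ and $2\leq n\leq 5$. Then the following are equivalent:
\begin{enumerate}
\item $\{\alpha\}=0$ in $K^M_n(k)/3$;
\item $X_{\alpha,3}$ has a $k$-point;
\item $X_{\alpha,3}$ is rational over $k$.
\end{enumerate}
In particular, $X_{\alpha,3}$ is a generic splitting variety for $\{\alpha\}$.
\end{theorem}

In this range, $\{\alpha\}=\{\beta\}$ thus implies that $X_{\alpha,3}$ and $X_{\beta,3}$ are stably birational, since each is rational over the function field of the other. This is the stable form of \cite[Conjecture 1.1]{Ngu}.

We do not settle \eqref{eq:best} in general. For arbitrary $\ell$ and $n$, we prove the following weaker statements.

\begin{theorem}\label{thm:uni}
Assume that $\mu_\ell\subset k$.
\begin{enumerate}
\item $X_{\alpha,\ell}$ is unirational over $k$ if and only if it has a $k$-point.
\item $\{\alpha\}=0$ if and only if $X_{\alpha,\ell}$ is unirational over a finite extension of $k$ of degree prime to $\ell$.
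\item If $n\geq3$ and $\{a_1,a_2,a_3\}=0$, then $X_{\alpha,\ell}$ is retract rational over $k$.
\end{enumerate}
\end{theorem}

If one starts the construction from a norm equation, as we do below, then $X_{\alpha,\ell}$ is also defined when $\mu_\ell\not\subset k$. In this generality \eqref{eq:best} is false, and the behaviour suggested in \cite{Sch} does occur.

\begin{theorem}\label{thm:roots}
Assume that $[k(\mu_\ell):k]\geq3$, that $a_1\notin k^{*\ell}$, and that $a_2$ is a norm from $k(\sqrt[\ell]{a_1})$. Then $\{\alpha\}=0$, and $X_{\alpha,\ell}$ is retract rational but not stably rational over $k$.
\end{theorem}

For instance, this applies to $k=\mathbb Q$, $\ell\geq 5$ and $\alpha=(2,1,a_3,\dots,a_n)$.

\subsection{Notation}\label{subsec:notation}
Varieties are quasi-projective and geometrically integral. For a smooth variety $Y$ of positive dimension and $a\in k^*$, we put
$$
V(Y):=\Sym^\ell(Y\times\A^1),\qquad \nu\Big(\sum_{i=1}^\ell(y_i,t_i)\Big):=t_1\cdots t_\ell,
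$$
and we let $W_a(Y)\subset V(Y)$ be the hypersurface $\{\nu=a\}$. Thus $W_a(Y)=(Y^\ell\times H_a)/S_\ell$, where $H_a:=\{t_1\cdots t_\ell=a\}\subset\A^\ell$. Over the locus of reduced cycles in $\Sym^\ell Y$, the variety $V(Y)$ is the total space of the tautological \'etale algebra, and $\nu$ is its norm. The birational class of $W_a(Y)$ depends only on that of $Y$ and on $a$ modulo $k^{*\ell}$.

For $n\geq3$, the variety $X_{\alpha,\ell}$ is by definition a smooth projective model of $W_{a_n}(X_{\alpha',\ell})$, where $\alpha'=(a_1,\dots,a_{n-1})$, see \cite[\S2]{SJ}. For $n=2$, we take a smooth projective model of $\{N_{L/k}=a_2\}$, where $L=k[x]/(x^\ell-a_1)$. If $\mu_\ell\subset k$, this is birational to the Severi--Brauer variety of the symbol algebra $(a_1,a_2)$, which is the usual starting point, see \cite[\S4]{Ngu}.

Given rational functions $f$ and $f'$ on $k$-varieties $V$ and $V'$, we write $(V,f)\sim(V',f')$ if some birational map over $k$ carries $f$ to $f'$. We will use the following observation for $\nu$ and for norm forms of degree $\ell$. Suppose that $f$ and $f'$ are regular, that their fibres over $k^*$ are varieties, and that the fibres over $a$ and $ac^\ell$ are isomorphic for all $a,c\in k^*$. Then $(V,f)\sim(V',f')$ implies that $\{f=a\}$ and $\{f'=a\}$ are birational for \emph{every} $a\in k^*$. Indeed, this holds with finitely many exceptions, and $ak^{*\ell}$ is infinite.

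\section{Three lemmas on symmetric powers}

In \cite{Sch}, the variety $W_a(Y)$ is studied through its projection to $Y^\ell/S_\ell$. We project to $H_a/S_\ell$ instead. This is the classical device behind the rationality of symmetric powers of affine space, cf.\ \cite{Mat}. For related arguments on Severi--Brauer varieties, see \cite{KS,Kol}.

\begin{lemma}\label{lem:weil}
There is a morphism $W_a(Y)\to\A^{\ell-1}$ whose generic fibre is the Weil restriction $R_{E/F}(Y_E)$, where $E$ is a separable extension of degree $\ell$ of $F=k(\A^{\ell-1})$. If $Y$ is rational (resp.\ retract rational) over $k$, then so is $W_a(Y)$.
\end{lemma}

\begin{proof}
The first $\ell-1$ elementary symmetric functions identify $H_a/S_\ell$ with $\A^{\ell-1}$. The group $S_\ell$ acts faithfully on $H_a$, so $k(H_a)/F$ is Galois with group $S_\ell$. Let $E=F(t_1)$ be the fixed field of $S_{\ell-1}$. The generic fibre of $W_a(Y)\to H_a/S_\ell$ is $(Y^\ell\times\Spec k(H_a))/S_\ell$, which is the description of $R_{E/F}(Y_E)$ by Galois descent.

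The functor $R_{E/F}$ takes dense open subsets of affine spaces to dense open subsets of affine spaces. Hence the generic fibre is rational (resp.\ retract rational) over $F$ if $Y$ is so over $k$. Since $F/k$ is purely transcendental, the lemma follows; in the retract rational case we use \cite[Lemma 2.5]{Sch}.
\end{proof}

\begin{lemma}\label{lem:points}
Let $Y$ be smooth and projective, and let $X$ be a smooth projective model of $W_a(Y)$ with $X(k)\neq\emptyset$. Then there is an \'etale $k$-algebra $L$ of degree $\ell$ with $Y(L)\neq\emptyset$ and $a\in N_{L/k}(L^*)$. If $Y$ is unirational over each factor field of $L$, then $X$ is unirational over $k$.
\end{lemma}

\begin{proof}
Put $K=k((\pi))$. Since $X$ has a smooth $k$-point, $X(K)$ is Zariski dense. So there is an \'etale $K$-algebra $B=\prod B_i$ of degree $\ell$, with $B_i$ fields, such that $Y(B)\neq\emptyset$ and $a=N_{B/K}(t)$ for some $t\in B$. Let $k_i$ be the residue field and $e_i$ the ramification index of $B_i$. The algebra $L:=\prod k_i^{e_i}$ has degree $\ell$, and $Y(L)\neq\emptyset$ because $Y$ is proper.

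If $L$ is a field, then $B/K$ is an unramified field extension, $t$ is a unit, and its reduction has norm $a$. Otherwise the degrees $[k_i:k]$ are smaller than $\ell$ and their greatest common divisor divides $\ell$. It is therefore $1$, and so $N_{L/k}:L^*\to k^*$ is onto.

For the last assertion, consider the natural morphism
$$
R_{L/k}(Y_L)\times\{N_{L/k}=a\}\longrightarrow W_a(Y).
$$
It is dominant, because over $\bar k$ it is the quotient map from $Y^\ell\times H_a$. The first factor is unirational by assumption. The second is isomorphic to a torus, hence unirational as well.
\end{proof}

The next lemma is a form of Nguyen's description of the case $n=3$, see \cite[\S5]{Ngu}.

\begin{lemma}\label{lem:eigen}
Let $A$ be a central simple $k$-algebra of degree $\ell$, with Severi--Brauer variety $\SB(A)$. Then $(V(\SB(A)),\nu)\sim(A,\Nrd)$.
\end{lemma}

\begin{proof}
Send an $\ell\times\ell$ matrix with distinct eigenvalues to the set of its pairs (eigenline, eigenvalue). This is a $\PGL_\ell$-equivariant birational map to $V(\CP^{\ell-1})$ which carries the determinant to $\nu$. Now twist by the $\PGL_\ell$-torsor of $A$.
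\end{proof}

\section{Proofs of Theorems \ref{thm:geom} and \ref{thm:uni}}

\begin{proof}[Proof of Theorem \ref{thm:geom}]
By Lemma \ref{lem:weil} and induction, it suffices to treat $n=2$. Over $K=k(\sqrt[\ell]{a_1})$ we have $K[x]/(x^\ell-a_1)=K\times L'$, so $\{N=a_2\}$ is isomorphic to the rational variety $R_{L'/K}\mathbb G_m$. If $\mu_\ell\subset k$, then a field that splits $\{a_1,a_2\}$ splits the symbol algebra, whose Severi--Brauer variety thus becomes $\CP^{\ell-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uni}]
A unirational variety over $k$ has a $k$-point. Conversely, we claim that if $X_{\alpha,\ell}(k)\neq\emptyset$, then $X_{\alpha,\ell}$ is unirational and $\{\alpha\}=0$. We argue by induction on $n$, for all fields at once. The case $n=2$ is classical. For $n\geq 3$, take $L$ as in Lemma \ref{lem:points}, with $a_n=N_{L/k}(t)$. Over each factor of $L$, the variety $X_{\alpha',\ell}$ is unirational and $\{\alpha'\}$ vanishes. So $X_{\alpha,\ell}$ is unirational, and $\{\alpha\}=N_{L/k}\{\alpha',t\}=0$. This proves (1). By transfer, it also proves the ``if'' part of (2).

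For the other direction we use that standard norm varieties are $\ell$-generic: over any field that splits a nonzero symbol, its standard norm variety has a closed point of degree prime to $\ell$. See \cite[Theorem 1.21 and \S2]{SJ}, \cite{Voe} and \cite[Chapter 10]{HW}.

Suppose that $\{\alpha\}=0$. Put $K=k(s_1,\dots,s_n)$ and $b_i=a_is_i^\ell$. The symbol of $\beta=(b_1,\dots,b_n)$ is nonzero over $k(b_1,\dots,b_n)$ and vanishes over $K$. Over $K$, the varieties $X_{\beta,\ell}$ and $X_{\alpha,\ell}$ are birational. Hence $X_{\alpha,\ell}$ has a zero-cycle of degree prime to $\ell$ over $K$, and by specialization over $k$. It thus has a closed point of degree prime to $\ell$, and (2) follows from (1).

For (3), we may assume $n=3$ by Lemma \ref{lem:weil}. Let $A=(a_1,a_2)$. Since $\{a_1,a_2,a_3\}=0$, the element $a_3$ is a reduced norm of $A$, see \cite[Theorem 12.2]{MS}. By Lemma \ref{lem:eigen}, $X_{\alpha,\ell}$ is then birational to $\{\Nrd=1\}$, hence to $W_1(\SB(A))$. The same lemma shows that $\Sym^\ell\SB(A)$ is stably rational. The generic fibre of $W_1(\SB(A))$ over it is the norm one torus of an extension of prime degree with Galois group $S_\ell$, which is retract rational \cite[Theorem 4.1]{End}. We conclude by \cite[Lemma 2.5]{Sch}.
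\end{proof}

\section{Five lemmas on cubic norms}\label{sec:cubic}

In this section and the next, $\ell=3$ and $\mu_3\subset k$. We show that in the cases relevant to Theorem \ref{thm:three}, the function $\nu$ behaves like a Pfister form, with birational maps in place of linear similarities.

Consider the cubic Jordan algebras $J_1\subset J_2\subset J_3$ of dimensions $3$, $9$ and $27$, where $J_1=k[x]/(x^3-a_1)$, where $J_2$ is the symbol algebra $A=(a_1,a_2)$, and where $J_3=A\oplus A\oplus A$ is the first Tits construction with norm
$$
N(x_0,x_1,x_2)=\Nrd(x_0)+a_3\Nrd(x_1)+a_3^{-1}\Nrd(x_2)-\Trd(x_0x_1x_2).
$$
The use of $J_3$ for mod $3$ symbols goes back to Serre and Rost; see also \cite[\S1]{KrM}. Let $J=J_m$ be one of these algebras. We need the following standard facts, see \cite{McC} and \cite[\S\S38--39]{KMRT}. Here $K$ is any extension of $k$.

\begin{enumerate}
\item[(J1)] Besides the cubic norm $N$, there are a quadratic map $x\mapsto x^\#$ and a symmetric bilinear form $\tr$ with $x^{\#\#}=N(x)x$, $N(x^\#)=N(x)^2$ and
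$$
N(x+y)=N(x)+\tr(x^\#,y)+\tr(x,y^\#)+N(y).
$$
The inverse $x^{-1}=x^\#/N(x)$ is an involution of $J^*:=\{N\neq0\}$. Over $\bar k$, the subalgebra $J_1$ becomes $\bar k^3$, where $N$ is the product of the coordinates and inverses are taken coordinatewise.

\item[(J2)] For $x\in J^*_K$, the Jordan operator $U_x$ is invertible and satisfies $N(U_xy)=N(x)^2N(y)$. So $N(x)U_x^{-1}$ multiplies $N$ by $N(x)$. Hence $D(K):=N(J_K^*)$ is the group of factors of linear similarities of $N_K$. It contains $K^{*3}$, and in particular $-1$.

\item[(J3)] If $N$ has a nontrivial zero over $K$, then $\{a_1,\dots,a_m\}=0$ in $K^M_m(K)/3$. For $m=3$, this holds because $N_K$ is anisotropic unless $a_3\in\Nrd(A_K^*)$.
\end{enumerate}

For $c\in k^*$, the hypersurface $\{N=c\}\subset J$ is a smooth variety. If it has a $K$-point, then it is unirational over $K$. Indeed, we may assume $c=1$ by (J2), and then $x\mapsto x^3/N(x)$ is a dominant map from $J^*$, as one sees from the differential at $1$.

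We fix $d\in k^*$ and put
$$
Y:=\{N=d\}\subset J,\qquad V:=V(Y),\qquad \phi(p,q):=\frac{N(p)-d}{N(q)-d}.
$$

We will use the embedding
$$
\iota:J\longrightarrow\CP(k\oplus J\oplus J\oplus k),\qquad x\longmapsto[1:x:x^\#:N(x)].
$$
The closure of its image is Freudenthal's twisted cubic over $J$. By (J1), inversion and translations extend to linear automorphisms of the ambient space. Inversion reverses the order of the four coordinates. A translation adds to each coordinate a linear function of the preceding ones.

By a \emph{curve} we mean a rational map $\gamma:\CP^1\dashrightarrow J$, defined over some extension of $k$. Let $T$ be the coordinate on $\CP^1$. Up to a scalar, there is a unique polynomial $f$ such that the entries of $f\cdot(1,\gamma,\gamma^\#,N(\gamma))$ are polynomials in $T$ without common factor. We call these entries the \emph{coordinates} of $\gamma$, their maximal degree the \emph{degree} of $\gamma$, and $f$ the \emph{denominator}. Thus $\deg\gamma$ is the degree of $\iota\circ\gamma$. For example, a scalar rational function of degree $r$ is a curve of degree $3r$. The curve $\gamma$ is regular at $t\in\A^1$ if and only if $f(t)\neq0$, and at $\infty$ if and only if $\deg f=\deg\gamma$. An equation $\gamma(t)=x$ includes the assertion that $\gamma$ is regular at $t$.

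For a nonzero polynomial $h$, let $\langle h\rangle$ be $h(0)$ divided by the leading coefficient. If $\gamma$ is regular at $0$ and $\infty$ and $N(\gamma(\infty))\neq d$, then $g:=f\cdot(N(\gamma)-d)$ is a polynomial of degree $\deg\gamma$, and
\begin{equation}\label{eq:bracket}
\langle g\rangle=\langle f\rangle\cdot\phi(\gamma(0),\gamma(\infty)).
\end{equation}

\begin{lemma}\label{lem:reduce}
Let $\tau$ be a rational function of degree one on $\CP^1$, with zero $t_1$ and pole $t_2$. Let $\gamma$ be a curve with $\gamma(t_1)=p$ and $\gamma(t_2)=q$, where $p-q$ is invertible. Define a curve $\delta$ by the equivalent formulas
\begin{equation}\label{eq:step}
\delta=\tau^{-1}\big((\gamma-q)^{-1}-(p-q)^{-1}\big),\qquad
\gamma=q+\big((p-q)^{-1}+\tau\delta\big)^{-1}.
\end{equation}
Then $\deg\gamma=\deg\delta+3$.
\end{lemma}

\begin{proof}
We may assume $\tau=T$. The curve $T\delta$ arises from $\gamma$ by translations and an inversion, so it has degree $j:=\deg\gamma$. Let $f_0,\dots,f_3$ be its coordinates. As $T\delta$ vanishes at $0$, the polynomial $f_i$ is divisible by $T^i$.

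The curve $v=\gamma-q$ vanishes at $\infty$. So the entries of $\iota(v^{-1})=[N(v):v^\#:v:1]$ vanish there to order at least $3,2,1,0$, and the last one is a unit. Translations preserve this property, whence $\deg f_i\leq j-3+i$. The polynomials $f_i/T^i$ represent $\iota\circ\delta$, so $\deg\delta\leq j-3$.

Conversely, multiplying the $i$-th coordinate of $\delta$ by $T^i$ gives $j\leq\deg\delta+3$.
\end{proof}

Iterating \eqref{eq:step} gives a variant of Thiele's interpolation by continued fractions. The case $r=1$ below is the known fact that three general points of Freudenthal's variety lie on a unique twisted cubic curve, see \cite{PR}.

\begin{lemma}\label{lem:interpolate}
For each $r\geq0$ there is an open subset $\Omega_r\subset(J\times\CP^1)^{2r+1}$, stable under permutations and under $\PGL_2$, with the following properties.
\begin{enumerate}
\item For each geometric point $(x_i,t_i)_i$ of $\Omega_r$, the $t_i$ are distinct, and there is a unique curve $\gamma$ of degree at most $3r$ with $\gamma(t_i)=x_i$ for all $i$. It has degree $3r$, and its coordinates, up to a scalar, depend regularly on the point of $\Omega_r$.
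\item $\Omega_r$ meets $(Y\times\A^1)^{2r+1}$.
\item $\Omega_1$ contains all triples with distinct scalars $x_i\in\bar k$ and distinct $t_i$.
\item If $\psi\in\bar k(T)$ is general of degree two and $t_1,t_2,t_3$ are distinct solutions of $\psi^3=d$, then the pairs $(\psi(t),t)$ with $t=0,\infty,t_1,t_2,t_3$ form a point of $\Omega_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct open sets $\Omega'_r$ that satisfy (1) and are stable under $\PGL_2$ and under common rescaling of the $x_i$. We then let $\Omega_r$ be the union of the permutations of $\Omega'_r$.

Put $\Omega'_0=J\times\CP^1$. For $r\geq1$, a tuple belongs to $\Omega'_r$ if the following conditions hold, where $\tau$ is as in Lemma \ref{lem:reduce}:
\begin{itemize}
\item the $t_i$ are distinct, and $x_i-x_2$ is invertible for all $i\neq2$;
\item the tuple $(x_i',t_i)_{i\geq3}$ lies in $\Omega'_{r-1}$, where
$$
x'_i:=\tau(t_i)^{-1}\big((x_i-x_2)^{-1}-(x_1-x_2)^{-1}\big);
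$$
\item the curve $\delta$ of degree $3r-3$ through this tuple is regular at $t_1$ and $t_2$, and $\delta(t_2)$ is invertible.
\end{itemize}
These conditions are open, independent of the choice of $\tau$, and invariant as required.

The second formula in \eqref{eq:step}, with $p=x_1$ and $q=x_2$, defines a curve $\gamma$ with $\gamma(t_i)=x_i$ for all $i$. It has degree $3r$ by Lemma \ref{lem:reduce}. Its coordinates arise from those of $\delta$ by multiplication with cubic forms and by a linear map, both of which locally depend regularly on the tuple. If $\tilde\gamma$ is any solution of degree at most $3r$, then Lemma \ref{lem:reduce} turns it into a curve of degree at most $3r-3$ through $(x'_i,t_i)_{i\geq3}$. This curve is $\delta$, and so $\tilde\gamma=\gamma$. This proves (1).

By induction, $\Omega'_r$ contains tuples with scalar $x_i$: start from a scalar tuple in $\Omega'_{r-1}$ with $\delta\neq0$, choose $t_1,t_2,x_1,x_2\in\bar k$ general, and define the other $x_i$ by \eqref{eq:step}. On the subalgebra $\bar k^3$, the whole construction works coordinatewise. So a tuple with $x_i\in\bar k^3$ lies in $\Omega'_r$ as soon as the three scalar tuples formed by its coordinates do. The surface $Y\cap\bar k^3$ is irreducible and dominates each coordinate line. This gives (2).

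Item (3) is immediate from the definition. In (4), use $0$ and $\infty$ as the first two nodes. Then \eqref{eq:step} turns $\psi$ into a function $\delta$ of degree one, which is finite at $0$ and at the $t_i$, and finite and nonzero at $\infty$. The values $\delta(t_i)$ are distinct, so (4) follows from (3).
\end{proof}

For $p,q,u\in J$ with $p-q$ and $u$ invertible, put
$$
\gamma_{p,q,u}:=q+\big((p-q)^{-1}+Tu\big)^{-1}.
$$
This is a curve of degree $3$, with values $p$ at $0$ and $q$ at $\infty$. Its denominator is $f=N((p-q)^{-1}+Tu)$.

\begin{lemma}\label{lem:cubics}
There is a birational map $J^3\dashrightarrow V$ sending $(p,q,u)$ to $\sum(\gamma(t_i),t_i)$, where $\gamma=\gamma_{p,q,u}$ and the $t_i$ are the roots of $g=f\cdot(N(\gamma)-d)$. In these coordinates,
\begin{equation}\label{eq:nu}
\nu=-\langle f\rangle\,\phi(p,q),\qquad \langle f\rangle=\frac1{N(p-q)N(u)} .
\end{equation}
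Moreover, $(V,\nu)\sim(J^3,N(u)\phi(p,q))$, and $W_1(Y)$ is rational over $k$.
\end{lemma}

\begin{proof}
The map is defined where $g$ has three distinct roots and is prime to $f$. In the other direction, take the curve $\gamma$ through a triple in $\Omega_1$, put $p=\gamma(0)$ and $q=\gamma(\infty)$, and let $u$ be the constant curve $\delta$ of Lemma \ref{lem:reduce} for $\tau=T$. For general scalars $p,q,u\in\bar k$, the $\gamma(t_i)$ are the three cube roots of $d$. So the first map is defined at this point, and by Lemma \ref{lem:interpolate}(3) the second is defined at its image. By uniqueness of interpolation, the two maps are inverse to each other.

Formula \eqref{eq:nu} follows from \eqref{eq:bracket}, since $\nu=-\langle g\rangle$. Replacing $u$ by $u^{-1}$ and applying (J2) over the field $k(p,q)$ turns $\nu$ into $N(u)\phi(p,q)$.

The generic fibre of $W_1(Y)\to\Sym^3Y$ is a torus of dimension two, hence rational \cite[\S4.9]{Vos}. So $W_1(Y)$ is birational to $\Sym^3Y\times\CP^2$. As $V$ is generically a vector bundle of rank three over $\Sym^3Y$, we get $k(W_1(Y))\cong k(V)^{\mathbb G_m}$, where $\mathbb G_m$ rescales the $t_i$. On $J^3$, this action fixes $p$ and $q$ and rescales $u$. Thus $W_1(Y)$ is birational to $J^2\times\CP(J)$.
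\end{proof}

To compare $W_e(Y)$ with $W_1(Y)$, we introduce the group
$$
M:=\{\lambda\in k^*\mid (V,\nu)\sim(V,\lambda\nu)\}.
$$
By Lemma \ref{lem:cubics} and (J2), it contains $D(k)$. Further elements come from curves of degree six, which link one triple of points of $Y$ to another.

\begin{lemma}\label{lem:link}
There is a finite set $\Sigma\subset k$, containing $0$ and $d$, such that $(c-d)/(c'-d)\in M$ for all $c,c'\in D(k)\setminus\Sigma$.
\end{lemma}

\begin{proof}
Let $z=\sum(y_i,t_i)\in V$ and $p_0,q_0\in J$, and suppose that $z$, $(p_0,0)$ and $(q_0,\infty)$ form a point of $\Omega_2$. Let $\Gamma$ be the curve of degree $6$ through them, let $F$ be its denominator, and put $G=F\cdot(N(\Gamma)-d)$. Suppose that $G$ has six distinct nonzero roots and is prime to $F$. Three of the roots are the $t_i$. The other three, say $t'_i$, define
$$
z':=\sum(\Gamma(t'_i),t'_i)\in V.
$$
Suppose finally that $z'$, $(p_0,0)$ and $(q_0,\infty)$ also form a point of $\Omega_2$.

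These conditions define an open subset $Z\subset V\times J^2$. It is nonempty by Lemma \ref{lem:interpolate}(4): take for $\Gamma$ a general scalar function of degree two. By uniqueness of interpolation, $z\mapsto z'$ is an involution of $Z$ over $J^2$. Let $O\subset J^2$ be the image of $Z$, a dense open subset.

Fix $(p_0,q_0)\in O(k)$ and put $\lambda=\phi(p_0,q_0)\in k^*$. We claim that $\lambda\in M$. The map $z\mapsto z'$ is a birational involution of $V$, so $(V,\nu)\sim(V,\nu')$ for $\nu'(z):=\nu(z')$. We compute $\nu'$ at the generic point $z$, which corresponds to a curve $\gamma=\gamma_{p,q,u}$ with denominator $f$. By \eqref{eq:bracket},
\begin{equation}\label{eq:product}
\nu\nu'=\langle G\rangle=\lambda\langle F\rangle .
\end{equation}
By (J1), the function $h:=fF\cdot N(\Gamma-\gamma)$ is bilinear in the coordinates of $\gamma$ and $\Gamma$. It is therefore a polynomial of degree at most $9$, and it is nonzero at $0$. Since $\Gamma-\gamma$ vanishes at each $t_i$, the polynomial $h$ vanishes there to order at least three. So $h$ is a constant multiple of $\prod(T-t_i)^3$, and
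$$
-\nu^3=\langle h\rangle=\langle f\rangle\langle F\rangle\,\frac{N(p_0-p)}{N(q_0-q)} .
$$
Combining this with \eqref{eq:nu} and \eqref{eq:product}, we find
$$
\nu'=\lambda\cdot\kappa\cdot N(u^{-1})\,\phi(q,p),\qquad
\kappa:=-\frac{\phi(p,q)^3\,N(q_0-q)}{N(p_0-p)\,N(p-q)} .
$$
The factor $\kappa$ does not involve $u$ and lies in $D(k(p,q))$. We replace $u$ by $u^{-1}$, remove $\kappa$ by (J2), and exchange $p$ and $q$. This gives
$$
(V,\nu')\sim(J^3,\lambda N(u)\phi(p,q))\sim(V,\lambda\nu),
$$
which proves the claim.

Let $O_1\subset J$ be the first projection of $O$. For $p_0,p_1\in O_1(k)$ there is some $q_0\in J$ with $(p_0,q_0),(p_1,q_0)\in O(k)$. Hence $\phi(p_0,p_1)=\phi(p_0,q_0)/\phi(p_1,q_0)\in M$. The open set $O_1$ meets all but finitely many of the varieties $\{N=c\}$, and these have dense $k$-points if $c\in D(k)$. The lemma follows.
\end{proof}

The last lemma is a norm principle. Its proof follows the induction on the degree familiar from the theorems of Springer and Knebusch on quadratic forms.

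\begin{lemma}\label{lem:norms}
Assume that $Y(k)=\emptyset$ and that, for every finite extension $K/k$,
\begin{equation}\label{eq:D}
D(K)=\{c\in K^*\mid\{a_1,\dots,a_m,c\}=0\text{ in }K^M_{m+1}(K)/3\}.
\end{equation}
Then $N_{L/k}(L^*)\subset M$ for every finite field extension $L/k$ with $Y(L)\neq\emptyset$.
\end{lemma}

\begin{proof}
By (J3), \eqref{eq:D} and the projection formula, every finite extension $K/k$ over which $N$ is isotropic satisfies
\begin{equation}\label{eq:isotropic}
Y(K)\neq\emptyset\qquad\text{and}\qquad N_{K/k}(K^*)\subset D(k).
\end{equation}

We argue by induction on $s=[L:k]$; the case $s=1$ is vacuous. Put $r=\lfloor s/2\rfloor$. Let $P$ be $R_{L/k}(Y_L\times\A^1_L)$ if $s$ is odd, and the product of this variety with $J\times\A^1$ if $s$ is even. Then $P$ is unirational over $k$, and $P_{\bar k}\subset(J\times\CP^1)^{2r+1}_{\bar k}$. By Lemma \ref{lem:interpolate}(2), the set $\Omega_r$ cuts out a dense open subset $P^\circ\subset P$. The curve $\gamma$ attached to a $k$-point of $P^\circ$ is defined over $k$, by uniqueness and Galois descent.

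Let $P'\subset P^\circ$ be the open subset where $\gamma$ is regular at $0$ and $\infty$ and $N(\gamma(0)),N(\gamma(\infty))\notin\Sigma$. To see that it is nonempty, take any $k$-point of $P^\circ$. The function $N(\gamma)\in k(T)$ takes the value $d$ at a geometric point. It is not identically $d$, because $Y(k)=\emptyset$. So it is nonconstant, and a general element of $\PGL_2(k)$ moves our point into $P'$.

Now let $t\in L^*$. Since $M$ contains $k^{*3}$, we may multiply $t$ by a cube. The coset $tL^{*3}$ is dense in $R_{L/k}\A^1_L$. So we may assume that $t$ is the $\A^1_L$-component of a $k$-point of $P'$. The conjugates of $t$ are then distinct, so its minimal polynomial $\chi$ has degree $s$. Let $\gamma$ be the corresponding curve, $f$ its denominator and $g=f\cdot(N(\gamma)-d)$. Then $g$ has degree $3r$, is divisible by $\chi$, and $g(0)\neq0$. By \eqref{eq:bracket} and Lemma \ref{lem:link},
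\begin{equation}\label{eq:gf}
\langle g\rangle/\langle f\rangle\in M.
\end{equation}

For an irreducible polynomial $\omega\in k[T]$, put $k_\omega=k[T]/(\omega)$. Note that $\langle\omega\rangle$ is a norm from $k_\omega$. Suppose that $\omega$ divides $f$ and that $N$ is anisotropic over $k_\omega$. Write $\gamma=\omega^{-j}\gamma_0$, where $j>0$ and $\gamma_0$ is regular and nonzero at $\omega$. Then $N(\gamma_0)$ is a unit at $\omega$, and
$$
\iota\circ\gamma=[\omega^{3j}:\omega^{2j}\gamma_0:\omega^j\gamma_0^\#:N(\gamma_0)].
$$
So $\omega$ has multiplicity $3j$ in $f$ and does not divide $g$. Together with \eqref{eq:isotropic}, this has two consequences.

First, $\langle f\rangle\in D(k)\subset M$, and so $\langle g\rangle\in M$ by \eqref{eq:gf}.

Second, $Y(k_\omega)\neq\emptyset$ for every irreducible factor $\omega$ of $g/\chi$. Indeed, if $\omega$ divides $f$, then $N$ must be isotropic over $k_\omega$. If it does not, then the value of $\gamma$ at $\omega$ is a point of $Y$. Since $\deg\omega\leq3r-s<s$, induction gives $\langle\omega\rangle\in M$.

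Therefore $N_{L/k}(t)=\pm\langle\chi\rangle$ lies in $M$.
\end{proof}

\section{Proof of Theorem \ref{thm:three}}

We first show that
\begin{equation}\label{eq:models}
X_{(a_1,\dots,a_{m+1}),3}\ \text{ is birational to }\ \{N=a_{m+1}\}\subset J_m\qquad(m=1,2,3).
\end{equation}
For $m=1$ this is the definition, and for $m=2$ it follows from Lemma \ref{lem:eigen}. For $m=3$, by Lemma \ref{lem:cubics} and Section \ref{subsec:notation}, it suffices to show that
\begin{equation}\label{eq:albert}
(J_3,N)\sim(A^3,\Phi),\qquad \Phi(p,q,u):=\Nrd(u)\,\frac{\Nrd(p)-a_3}{\Nrd(q)-a_3}.
\end{equation}
Introduce birational coordinates $(x_0,y,w)$ on $J_3$ by
$$
x_1=x_0y,\qquad x_2=\Nrd(x_0)\,y^{-1}wx_0^{-2},
$$
and put $\eta=a_3\Nrd(y)$. Then
\begin{align*}
N&=\Nrd(x_0)\big(1+\eta+\eta^{-1}\Nrd(w)-\Trd(w)\big)\\
&=\Nrd(x_0)\,\frac{\Nrd(1-w)-\eta^{-1}\Nrd(\eta-w)}{1-\eta},
\end{align*}
where the second equality follows by expanding the reduced characteristic polynomial of $w$. Now put
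$$
p=y^{-1}(\eta-w)(1-w)^{-1},\qquad q=y^{-1},\qquad u=-x_0(1-w)y^{-1}.
$$
This change of variables is birational, because $(\eta-w)(1-w)^{-1}=1+(\eta-1)(1-w)^{-1}$. Substituting gives $\Phi=a_3N$. Since $a_3=N(0,1,0)$, (J2) yields \eqref{eq:albert}, and hence \eqref{eq:models}.

We turn to the theorem. Clearly (3) implies (2), and (2) implies (1) by Theorem \ref{thm:uni}. We prove that (1) implies (3) by induction on $n$, for all fields at once. The case $n=2$ is contained in Theorem \ref{thm:geom}.

Let $n=m+2$ with $m\in\{1,2,3\}$. We apply Section \ref{sec:cubic} with $J=J_m$ and $d=a_{m+1}$, and we put $e=a_n$. By \eqref{eq:models}, $X_{\alpha',3}$ is birational to $Y$, and $X_{\alpha,3}$ is birational to $W_e(Y)$. If $Y(k)\neq\emptyset$, then $Y$ is rational by induction, and we conclude by Lemma \ref{lem:weil}. So assume that $Y(k)=\emptyset$. The induction hypothesis and \eqref{eq:models}, applied to the tuples $(a_1,\dots,a_m,c)$, give \eqref{eq:D}. Thus Lemma \ref{lem:norms} applies.

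Since $\{\alpha\}=0$, Theorem \ref{thm:uni} provides a finite extension $k'/k$ of degree prime to $3$ with $X_{\alpha,3}(k')\neq\emptyset$. By Lemma \ref{lem:points}, $e=N_{L/k'}(t)$ for an \'etale $k'$-algebra $L$ with $X_{\alpha',3}(L)\neq\emptyset$. By induction, $Y$ is rational over each factor of $L$, so $Y(L)\neq\emptyset$. Lemma \ref{lem:norms} now gives
$$
e^{[k':k]}=N_{L/k}(t)\in M.
$$
As $e^3\in M$, we get $e\in M$. Hence $W_e(Y)$ is birational to $W_1(Y)$, which is rational by Lemma \ref{lem:cubics}. \qed

\section{Proof of Theorem \ref{thm:roots}}

The symbol vanishes by the projection formula. Let $S$ be the norm one torus of $k(\sqrt[\ell]{a_1})/k$. Since $a_2$ is a norm, $S$ is birational to $X_{(a_1,a_2),\ell}$. The Galois closure of this extension has group $\mathbb Z/\ell\rtimes\mathbb Z/r$, where $r=[k(\mu_\ell):k]$ and the action is faithful. By \cite[Theorem 3.1]{End}, such a torus is retract rational, and it is not stably rational when $r\geq3$. Thus $X_{\alpha,\ell}$ is retract rational by Lemma \ref{lem:weil}.

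For a smooth variety $U$, let $\Lambda(U)$ be the Galois lattice $\bar k[U]^*/\bar k^*$. We claim that $X_{\alpha,\ell}$ has a smooth birational model $U$ with
\begin{equation}\label{eq:units}
\Pic U_{\bar k}=0\qquad\text{and}\qquad\Lambda(U)\cong\widehat S\oplus Q,
\end{equation}
where $\widehat S$ is the character lattice and $Q$ is a permutation lattice. For $n=2$, take $U=S$. Suppose that $U$ is such a model for $\alpha'$. Let $H^\circ\subset H_{a_n}$ be the locus where the $t_i$ are distinct, and put
$$
B=H^\circ/S_\ell\subset\A^{\ell-1},\qquad U'=(U^\ell\times H^\circ)/S_\ell .
$$
By Rosenlicht's lemma, an invariant unit on $(U^\ell\times H^\circ)_{\bar k}$ has the form $v(y_1)\cdots v(y_\ell)\,b$, with units $v$ on $U_{\bar k}$ and $b$ on $B_{\bar k}$. So $\Lambda(U')\cong\Lambda(U)\oplus\Lambda(B)$, and $\Lambda(B)$ is a permutation lattice.

The morphism $U'\to B$ is smooth with geometrically integral fibres, and $\Pic B_{\bar k}=0$. So $\Pic U'_{\bar k}$ injects into the Picard group of the generic fibre over $\bar k(B)$. This fibre has the $S_\ell$-cover $U^\ell_E$, where $E=\bar k(H^\circ)$. As $U_{\bar k}$ is rational with trivial Picard group, $\Pic U^\ell_E=0$ by \cite[Lemme 6.6]{San}. The units of $U^\ell_E$ are an extension of $\Lambda(U)^\ell$ by $E^*$. Both modules have trivial $H^1(S_\ell,-)$, by Shapiro's lemma and Hilbert 90. The Hochschild--Serre sequence gives $\Pic U'_{\bar k}=0$, which proves the claim.

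Let $X$ be a smooth compactification of a model $U$ of $X_{\alpha,\ell}$ as in \eqref{eq:units}. The boundary divisors span a permutation lattice $Q_1$, and there is an exact sequence
$$
0\longrightarrow\widehat S\oplus Q\longrightarrow Q_1\longrightarrow\Pic X_{\bar k}\longrightarrow0 .
$$
If $X$ were stably rational, then $\Pic X_{\bar k}$ would be stably permutation, see \cite[\S2.A]{CTS}. Adding a permutation lattice to the last two terms, we could assume that both are permutation lattices. By Hilbert 90, the dual sequence of tori would then show that $S$ is stably rational, a contradiction. \qed

\begin{remark}
For $\mu_\ell\subset k$, we leave \eqref{eq:best} open when $\ell=3$ and $n\geq6$, and when $\ell\geq5$ and $n\geq3$. In the first case, Theorem \ref{thm:three} and Lemma \ref{lem:weil} show that $X_{\alpha,3}$ is rational whenever $\{a_1,\dots,a_5\}=0$. In the second case, Lemma \ref{lem:eigen} shows that already for $n=3$ the question is equivalent to the rationality problem for $\mathrm{SL}_1(A)$, where $A$ is a symbol algebra of degree $\ell$.
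\end{remark}

\end{document}
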